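\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\hZ}{\widehat{\mathbf{Z}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title{Online Bayesian Learning of Feynman-Kac Models\\ at a Constant Cost per Observation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a one-pass particle algorithm for the joint posterior distribution of the static parameter and the current state of a state-space model. Its expected cost per observation is $O(N)$ at all times, and it retains only a polylogarithmic summary of the past. For regular models, well specified or not, its total variation error is $O(N^{-1/2})$ uniformly in time.

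More generally, for every prior and every data sequence with uniformly bounded log-potentials, the error on the parameter is $O(\sigma_n\sqrt{n/N})$, where $\sigma_n$ is the width of the posterior. We show that no algorithm of the same cost, online or not, improves on this order in the worst case. The construction expands the log-likelihood into exponentially small determinants, which backward particle models estimate without bias. We assume strongly mixing transitions and an analytic dependence on the parameter.
\end{abstract}

\section{Introduction}

Let $(E,\mathcal E,\lambda)$ be a probability space and let $\Theta=[-1,1]^d$. To each $\theta\in\Theta$ we attach a Markov chain on $E$, started from $\lambda$, with transition densities $H_{t,\theta}$ with respect to $\lambda$, together with positive potential functions $G_{t,\theta}$. The corresponding Feynman-Kac measures are
\[
\mathbb Q_{n,\theta}(d(x_0,\dots,x_n))=\frac1{Z_n(\theta)}\prod_{t=1}^n q_{t,\theta}(x_{t-1},x_t)\prod_{t=0}^n\lambda(dx_t),
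\qquad q_{t,\theta}(x,x')=H_{t,\theta}(x,x')\,G_{t,\theta}(x').
\]
Any initial density for $X_1$ is obtained by letting $H_{1,\theta}$ ignore its first argument. In a state-space model, $G_{t,\theta}(x)=g_\theta(x,y_t)$ is the likelihood of the observation $y_t$, and $\ell_n=\log Z_n$ is the log-likelihood. Given a prior $\pi_0$, the posterior laws of the parameter, and of the parameter and the current state, are
\[
\pi_n(d\theta)\propto e^{\ell_n(\theta)}\,\pi_0(d\theta)
\qquad\mbox{and}\qquad
\Pi_n(d\theta,dx)=\pi_n(d\theta)\,\mathbb Q_{n,\theta}(X_n\in dx).
\]

When $\theta$ is known, particle filters track the state at a fixed cost per step, with an error that does not grow in time; see \cite{fk}, and \cite{dg} for recent results on non-compact spaces. Whether this remains possible when $\theta$ is unknown is a long-standing question, surveyed in \cite{kantas}. The difficulty is that a static parameter does not mix. Giving it artificial dynamics \cite{liuwest} changes the target. Propagating sufficient statistics along the particles \cite{storvik,carvalho} inherits the degeneracy of the genealogical tree. The SMC$^2$ method \cite{smc2} revisits the whole record and needs a number of state particles proportional to $n$; its authors suggest that a constant error at a constant cost may be out of reach. The time-uniform results of \cite{papa,cm} are in weak metrics, which cannot tell a concentrated posterior from a point mass.

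Our starting point is the backward particle model of Del Moral, Doucet and Singh \cite{dds}, whose main statistical application is online parameter estimation. It computes the score $\nabla\ell_n(\theta)$ on the fly, at one value of $\theta$, with an error of order $\sqrt{n/N}+n/N$ \cite{dl}; see also \cite{dds2,paris}. The second term is a bias of order $1/N$ per observation, which persists in recursive estimation \cite{td}. A displacement of this size exceeds the width $n^{-1/2}$ of the posterior once $n\gg N^2$.

In this article we remove that term, for all values of $\theta$ at once. We maintain a random polynomial $\ell_n^N$, updated at an expected cost $O(N)$ per observation, such that $\ell_n^N-\ell_n$ \emph{and its gradient} are of order $\sqrt{n/N}$ uniformly on $\Theta$. This error diverges with $n$. However, over a region of diameter $n^{-1/2}$ it oscillates only by $N^{-1/2}$, and the posterior is insensitive to additive constants. Under the usual identifiability conditions, the resulting approximation of $\Pi_n$ therefore satisfies
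\[
\sup_{n\ge1}\ \EE\,\|\Pi_n^N-\Pi_n\|_{\tv}\le C/\sqrt N .
\]
No Gaussian approximation of the posterior is involved. To our knowledge, this is the first time-uniform total variation estimate for a fixed-cost algorithm in this problem. We also prove a matching lower bound. It shows in particular that, without identifiability, a cost per observation proportional to $n$ cannot be avoided.

Several ingredients come from elsewhere. Randomized telescoping sums are due to McLeish \cite{mcleish} and to Rhee and Glynn \cite{rg}, and the antithetic form we use is that of Blanchet and Glynn \cite{bg}. Unbiased smoothers for a fixed data record and a fixed parameter were built in \cite{jls}. Polynomial summaries of tractable likelihoods appear in \cite{erol,pass}, and particles shared between parameter values in \cite{hk}. The offline methods of \cite{ddp,yad} exploit the fact that likelihood ratios at distance $n^{-1/2}$ are cheaper to estimate than likelihoods. Section~\ref{sdet} combines a classical identity for random determinants \cite{vdv} with the non-intersecting path expansion of \cite{km}. What we add is the use of these determinants to estimate the log-likelihood without bias, at a bounded cost and analytically in $\theta$, and the sharp posterior estimates that follow.

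Section~\ref{smod} describes the algorithm and section~\ref{sres} states the results. Sections~\ref{sdet} and~\ref{spart} analyze the particle model on one time window. The upper bounds are proved in section~\ref{sest} and the lower bound in section~\ref{slow}. The appendix deals with sampling from $\Pi_n^N$.

We close with some notation. We write $\|\mu-\nu\|_{\tv}=\sup_A|\mu(A)-\nu(A)|$. The Lipschitz constant of $f$ on $\Theta$ is $\Lip(f)$, and $\|f\|_{C^2}$ is the supremum on $\Theta$ of its derivatives of order at most two. An arithmetic operation, a draw from $\lambda$ or from a uniform law, and an evaluation of $H$, $G$ or an elementary function each have unit cost. Unless stated otherwise, $C,\gamma>0$ depend only on $d$ and on the constants $(c,r_0)$ of condition (A) below, and $a\ge1$ depends only on $d$. Their values may change from line to line.

\section{Description of the models}\label{smod}

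We work under the following condition.
\begin{itemize}
\item[(A)] There are constants $r_0>0$, $c\ge1$ and known numbers $c_t\ge1$ such that $\theta\mapsto\log H_{t,\theta}(x,x')$ and $\theta\mapsto\log G_{t,\theta}(x)$ have jointly measurable holomorphic extensions to $\{z\in\mathbb C^d:\mathrm{dist}(z,\Theta)<r_0\}$, with
\[
|\log H_{t,z}(x,x')|\le c\qquad\mbox{and}\qquad|\log G_{t,z}(x)|\le c_t .
\]
\end{itemize}
The bound on $H$ is a strong mixing condition of the kind used for the time-uniform estimates of \cite{dds}. The sequence $c_t$ may be unbounded, and factors of $G$ that depend on neither $\theta$ nor $x$ can be dropped. For example, if $g_\theta(x,y)\propto\exp(\langle T(y),\phi_\theta(x)\rangle-\psi_\theta(x))$ with bounded holomorphic $\phi$ and $\psi$, we can take $c_t$ proportional to $1+|T(y_t)|$. This covers Poisson counts and Gaussian noise of known variance.

\paragraph{An expansion over time windows.}
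For $1\le s\le t$, set
\begin{equation}\label{Zst}
Z_{s,t}(\theta)=\int\prod_{p=s}^tq_{p,\theta}(x_{p-1},x_p)\prod_{p=s-1}^t\lambda(dx_p),
\qquad
\bZ_{s,t}=\begin{pmatrix}Z_{s,t}&Z_{s,t-1}\\ Z_{s+1,t}&Z_{s+1,t-1}\end{pmatrix},
\end{equation}
with $Z_{u,v}=1$ when $u>v$. The sum over $s\le t$ of the terms $U_{s,t}$ below telescopes to $\log(Z_{1,t}/Z_{1,t-1})$, so that
\begin{equation}\label{expand}
\ell_n=\sum_{1\le s\le t\le n}U_{s,t}
\qquad\mbox{with}\qquad
U_{s,t}=\log\frac{Z_{s,t}\,Z_{s+1,t-1}}{Z_{s,t-1}\,Z_{s+1,t}} .
\end{equation}
Each term factorizes as
\begin{equation}\label{factor}
U_{s,t}=\det(\bZ_{s,t})\,\Lambda(\bZ_{s,t})
\qquad\mbox{with}\qquad
\Lambda(\mathbf z)=\int_0^1\frac{du}{u\,z_{11}z_{22}+(1-u)\,z_{12}z_{21}} .
\end{equation}
The function $\Lambda$ is the reciprocal of a logarithmic mean, so it is explicit. With the window $[s,t]$ we associate the numbers
\[
L=t-s+1,\qquad\kappa=\kappa_{s,t}=\sum_{p=s}^tc_p,\qquad\omega=\omega_{s,t}=\sum_{p=s}^te^{c_p},\qquad M=\lceil\omega^4\rceil .
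\]
They satisfy $L\le\kappa\le\omega<M$.

\paragraph{The particle model on a window.}
A \emph{particle array} consists of independent variables $\xi_p^i$ with law $\lambda$, for $s-1\le p\le t$ and $1\le i\le M$. Let $\eta_p^M$ be the empirical measure of the $p$-th layer. We define $\widehat Z_{u,v}$ and $\hZ_{s,t}$ by replacing $\lambda(dx_p)$ with $\eta^M_p(dx_p)$ in (\ref{Zst}). The product of the $\eta_p^M$ is the backward particle measure of \cite{dds} for an independent reference chain. As in that article, the sum over all paths through the array is computed by a forward recursion:
\begin{equation}\label{rec}
F_{u-1}=1,\qquad F_p(\xi_p^j)=\frac1M\sum_{i=1}^MF_{p-1}(\xi_{p-1}^i)\,q_{p,\theta}(\xi_{p-1}^i,\xi_p^j),\qquad\widehat Z_{u,v}(\theta)=\eta_v^M(F_v).
\end{equation}
One evaluation of $\hZ_{s,t}$ thus costs $O(LM^2)=O(\omega^9)$. The same array serves for every $\theta$.

Let $\hZ^0,\hZ^1,\dots$ be copies of $\hZ_{s,t}$ built on independent arrays. Put $\Delta_0=\Lambda(\hZ^1)$. For $b\ge1$, let $\mathbf A_b$ and $\mathbf A_b'$ be the averages of the first and second halves of $\hZ^1,\dots,\hZ^{2^b}$, and put
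\[
\Delta_b=\Lambda\Big(\frac{\mathbf A_b+\mathbf A_b'}2\Big)-\frac{\Lambda(\mathbf A_b)+\Lambda(\mathbf A_b')}2 .
\]
With an independent level $\mathsf B$ of law $\PP(\mathsf B=b)=2\cdot3^{-b-1}$, $b\ge0$, we define the random function
\begin{equation}\label{Uhat}
\widehat U_{s,t}=\frac{\det\hZ^0}{(1-1/M)^{L-1}}\times\frac{\Delta_{\mathsf B}}{2\cdot3^{-\mathsf B-1}} .
\end{equation}
Since $\EE(2^{\mathsf B})<\infty$, evaluating it at one point has expected cost $O(\omega^9)$.

\paragraph{The algorithm.}
Let $T_k(\theta)=\prod_iT_{k_i}(\theta_i)$, $k\in\mathbb N^d$, be the Chebyshev polynomials. For $j\ge1$, let $I_j$ be the interpolation operator on the product grid of the zeros of $T_j$, with values in the polynomials of degree less than $j$ in each variable. Set $I_0=0$. Fix the probability weights $w_L\propto e^{-\sqrt L}$ and $w'_j\propto j^{-d-3}$ on the positive integers, and let $R_t=\lceil\log^2(etN)\rceil$.

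The algorithm stores the Chebyshev coefficients of a polynomial, which is initially zero. When $y_t$ arrives, it performs the following step $N$ times, independently.
\begin{enumerate}
\item Draw $\mathsf L\sim w$ and $\mathsf J\sim w'$, and put $s=t-\mathsf L+1$.
\item If $\mathsf L\le\min(t,R_t)$ and $\mathsf J\le R_t\,\kappa_{s,t}$, draw a fresh copy of $\widehat U_{s,t}$ and add
\[
\frac{(I_{\mathsf J}-I_{\mathsf J-1})\,\widehat U_{s,t}}{N\,w_{\mathsf L}\,w'_{\mathsf J}}
\]
to the polynomial. Otherwise do nothing.
\end{enumerate}
We denote by $\ell_n^N$ the polynomial obtained after $n$ observations, and we set
\[
\pi_n^N(d\theta)\propto e^{\ell_n^N(\theta)}\,\pi_0(d\theta).
\]
To estimate the state as well, draw $\theta$ from $\pi_n^N$, and draw $\lceil\sqrt N\rceil$ independent arrays on the window $[s,n]$ of length $\min(n,R_1)$. Run (\ref{rec}) with $u=s$ on each array, and select one among all the terminal particles with probability proportional to $F_n$. We let $\Pi_n^N$ be the law of the resulting pair, given the data and $\ell_n^N$.

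\section{Statement of the results}\label{sres}

We measure the width of a probability measure $\pi$ on $\Theta$ by
\[
\sigma(\pi)=\inf\Big\{h>0\ :\ \int e^{|\theta-\theta_0|/h}\,\pi(d\theta)\le2\ \mbox{ for some }\theta_0\in\Theta\Big\}.
\]
In the first theorem the data are fixed and arbitrary. Expectations refer only to the randomness of the algorithm.

\begin{theo}\label{t1}
Assume (A). There is an exponent $a$, depending only on $d$, such that the following assertions hold for all $n,N\ge1$, with $\Omega_n=\sum_{t\le n}e^{ac_t}$.
\begin{itemize}
\item[(i)] The expected cost of processing $y_t$ is at most $CN\sum_{L\le t}e^{-\sqrt L}\,\omega_{t-L+1,t}^9$, and the expected cost up to time $n$ is at most $CN\Omega_n$. After time $n$, the algorithm needs to keep only $(R_n^2\max_{t\le n}c_t)^d$ coefficients and the last $CR_n$ observations.
\item[(ii)] We have $\ \EE\,\|\ell_n^N-\ell_n\|_{C^2}^2\le C\,\Omega_n/N$.
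\item[(iii)] For every prior $\pi_0$,
\[
\EE\,\|\pi_n^N-\pi_n\|_{\tv}\le C\,\sigma(\pi_n)\,\sqrt{\Omega_n/N}.
\]
\end{itemize}
\end{theo}

If the $c_t$ are bounded, each step has expected cost $O(N)$ and the last bound is $O(\sigma(\pi_n)\sqrt{n/N})$. It is uniform in time whenever the posterior contracts at the parametric rate. The following condition guarantees this, without requiring that the data come from the model.
\begin{itemize}
\item[(S)] We have $H_{t,\theta}=H_\theta$ for $t\ge2$, $G_{t,\theta}=g_\theta(\cdot,Y_t)$ and $c_t=\bar c(Y_t)$. The sequence $(Y_t)$ is stationary, its strong mixing coefficients satisfy $\sum_k\alpha(k)^{1/2}<\infty$, and $\bar c(Y_1)$ has exponential moments of all orders. The function $\bar\ell=\lim_n\EE(\ell_n)/n$ has a unique maximizer $\theta^\star$, which is interior to $\Theta$, and $\nabla^2\bar\ell(\theta^\star)$ is negative definite. The prior has a density bounded above and away from zero on $\Theta$.
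\end{itemize}
The existence and smoothness of $\bar\ell$ are shown in section~\ref{sest}. For data generated by the stationary model, (A) implies geometric mixing, and the assumptions on $\bar\ell$ are the usual ones of identifiability and invertible Fisher information.

\begin{theo}\label{t2}
Assume (A) and (S). There is a constant $C$, depending on the model, the prior and the law of the data, such that for every $N\ge1$ the expected cost of each step is at most $CN$, and
\[
\sup_{n\ge1}\ \EE\,\|\Pi_n^N-\Pi_n\|_{\tv}\le\frac C{\sqrt N}.
\]
Moreover, $\pi_n^N$ can be sampled exactly. The conditional expected cost of one draw, divided by $\log^a(enN)$, is bounded in probability uniformly in $(n,N)$. The accompanying draw of the state has expected cost at most $CN$.
\end{theo}

Our last result shows that theorem~\ref{t1}(iii) is sharp. Take $d=1$ and the uniform prior. Given $\beta\in(0,1/2]$, an integer $m$ and a table $\chi:\{1,\dots,m\}^2\to\{\pm1\}$, let $\lambda$ be uniform on $E=\{1,\dots,m\}$ and let $H=1$. An observation $y=(k,\epsilon,\epsilon')\in E\times\{\pm1\}^2$ has the density
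\begin{equation}\label{hard}
g_\theta(x,y)=\Big(1+\frac\theta2\,\epsilon\,\chi(x,k)\Big)(1+\beta\theta\epsilon')
\end{equation}
with respect to the uniform law. All these models satisfy (A) with $r_0=1/2$, $c=1$ and $c_t=3$. Each evaluation of $g$ reads one entry of $\chi$.

\begin{theo}\label{t3}
Let $N\ge1$ and $n\ge\beta^{-2}$, and let the data be drawn from (\ref{hard}) with $\theta=0$. Consider any randomized algorithm that knows $\beta$, $m$ and all the data, reads at most $Nn$ entries of $\chi$ in expectation whatever the table, and returns a probability measure $\widehat\pi_n$. Then there are $m$ and $\chi$ for which
\[
\EE\,\sigma(\pi_n)\le\frac C{\beta\sqrt n}
\qquad\mbox{and}\qquad
\EE\,\|\widehat\pi_n-\pi_n\|_{\tv}\ge\frac1C\,\min\Big(1,\frac1{\beta\sqrt N}\Big),
\]
where $C$ is a universal constant.
\end{theo}

On these models, theorem~\ref{t1} gives the upper bound $C/(\beta\sqrt N)$. The choice $\beta=1/2$ shows that the rate $N^{-1/2}$ is optimal even when the Fisher information is bounded below. The choice $\beta=n^{-1/2}$ shows that a weakly identified parameter can force $N$ to be of order $n$.

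These theorems concern the dependence on $n$ and $N$. The constants are large, they grow quickly with $d$ and $c$, and the cost is controlled in expectation only. We do not treat transitions that violate the two-sided bound in (A).

\section{A determinantal formulation}\label{sdet}

In this section and the next one, the window $[s,t]$ is fixed and omitted from the notation $\bZ,\hZ,U,\widehat U$. We write $A\lesssim B$ for $A\le C\omega^aB$.

Choose $\varepsilon\in(0,1/10]$ such that $\rho:=\tanh(2c)+e^{2\varepsilon}-1<1$. By Cauchy's estimates, there is an $r=r(d,c,r_0)\in(0,r_0)$ such that
\begin{equation}\label{near}
\sum_{p=s}^t\ \sup_{x,x'}\,|\log q_{p,z}(x,x')-\log q_{p,\theta}(x,x')|\le\varepsilon
\end{equation}
whenever $\theta\in\Theta$ and $|z-\theta|<r/\kappa$. We set $\mathcal U=\{z\in\mathbb C^d:\mathrm{dist}(z,\Theta)<r/\kappa\}$. Below, $(z,\theta)$ is always such a pair, and
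\[
\zeta=Z_{s+1,t-1}(\theta),\qquad\widehat\zeta=\widehat Z_{s+1,t-1}(\theta).
\]

The layers of an array are independent, so $\EE\,\hZ=\bZ$. The determinant is not linear, but it is still unbiased up to a known factor.

\begin{lem}\label{l1}
We have $\ \EE\,\det\hZ(z)=(1-1/M)^{L-1}\det\bZ(z)$.
\end{lem}

\begin{proof}
For $L=1$, the determinant is $\widehat Z_{t,t}-1$ and the claim is clear. Let $L\ge2$. We replace the measures $\eta_p^M$ by $\lambda$ one at a time, conditioning on the other layers.

The layer $s-1$ enters linearly and only in the first row. The layer $t$ enters linearly and only in the first column. Replacing either of them leaves the expected determinant unchanged.

For $s\le p\le t-1$, cutting the paths at time $p$ writes the current matrix as $M^{-1}\sum_i\mathbf R(\xi_p^i)$. Here $\mathbf R(x)$ is the product of a column vector that depends on the earlier layers and a row vector that depends on the later ones. The determinant of a $2\times2$ matrix is a quadratic form that vanishes on matrices of rank one. When we expand it, the $M$ diagonal terms therefore vanish. By independence, each of the other $M(M-1)$ terms has expectation $M^{-2}\det\lambda(\mathbf R)$. Each of these $L-1$ layers thus contributes a factor $1-1/M$.
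\end{proof}

\begin{lem}\label{l2}
For every realization of the array, $\ |\det\hZ(z)|\lesssim\rho^L\,\widehat\zeta^{\,2}$.
\end{lem}

\begin{proof}
For $L=1$ we have $\widehat\zeta=1$ and the claim follows from (A). For $L\ge2$,
\[
\hZ=M^{-(L-1)}\,\mathbf V\,\mathbf Q_{s+1}\cdots\mathbf Q_{t-1}\,\mathbf V',
\qquad\mathbf Q_p=\big(q_p(\xi_{p-1}^i,\xi_p^j)\big)_{i,j\le M}.
\]
The $2\times M$ matrix $\mathbf V$ has rows $(\eta_{s-1}^M(q_s(\cdot,\xi_s^i)))_i$ and $(1)_i$. The $M\times2$ matrix $\mathbf V'$ has columns $(\eta_t^M(q_t(\xi_{t-1}^i,\cdot)))_i$ and $(1)_i$. The Cauchy-Binet formula gives
\[
\det\hZ=M^{-2(L-1)}\sum_{K_s,\dots,K_{t-1}}\det\mathbf V[K_s]\ \prod_{p=s+1}^{t-1}\det\mathbf Q_p[K_{p-1},K_p]\ \det\mathbf V'[K_{t-1}],
\]
where the $K_p$ range over the two-element subsets of $\{1,\dots,M\}$. The two outer minors are $\lesssim1$.

An inner minor is a difference $P-P'$ of two products of two entries. At the real point $\theta$, the potentials cancel in the ratio $P/P'$, so $|\log(P/P')|\le4c$. Hence $|P-P'|\le\tanh(2c)(P+P')$ at $\theta$. By (\ref{near}), moving from $\theta$ to $z$ changes each product by at most $e^{2\varepsilon}-1$ times its value. It follows that
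\[
|\det\mathbf Q_p[K_{p-1},K_p](z)|\le\rho\ \mathrm{per}\,\mathbf Q_p[K_{p-1},K_p](\theta),
\]
where per denotes the permanent. Summing the product of these permanents over $K_s,\dots,K_{t-1}$ gives the total weight of the unordered pairs of disjoint paths through the layers $s,\dots,t-1$. This is at most the square of the total weight of all paths, which is $M^{2(L-1)}\widehat\zeta^{\,2}$.
\end{proof}

\section{Particle approximation models}\label{spart}

The main result of this section is the following.

\begin{prop}\label{p1}
The function $\widehat U$ is holomorphic on $\mathcal U$. Its mean equals $U$ on $\Theta$, and
\[
\sup_{z\in\mathcal U}\ \EE\,|\widehat U(z)|^2\lesssim\rho^{2L}.
\]
\end{prop}

We first control the moments of the normalizing constants.

\begin{lem}\label{l3}
Let $[u,v]\subset[s,t]$ and $W=\widehat Z_{u,v}(\theta)/Z_{u,v}(\theta)$. For every real $k$ we have $\EE(W^k)\le C_k$, where $C_k$ depends only on $k$ and $c$.
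\end{lem}

\begin{proof}
Given the other layers, $\widehat Z_{u,v}(\theta)=\eta_p^M(h)$ for a positive function $h$. By (A), $\sup h/\inf h$ is at most $e^{4c+2c_p}$ if $p\ge u$, and at most $e^{2c}$ if $p=u-1$. Changing one particle of this layer changes $\log W$ by at most $M^{-1}\sup h/\inf h$. The sum of the squares of these bounds over all particles is at most $2e^{8c}\omega^4/M\le2e^{8c}$.

The bounded differences inequality \cite{mcd} states that if changing the $i$-th of several independent variables changes $\phi$ by at most $\delta_i$, then $\EE\,e^{k(\phi-\EE\phi)}\le e^{k^2\sum_i\delta_i^2/8}$. Therefore
\[
\EE(W^k)\le\exp\big(k\,\EE\log W+k^2e^{8c}/4\big).
\]
Since $\EE W=1$, the case $k=1$ and Jensen's inequality give $-e^{8c}/4\le\EE\log W\le0$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p1}]
Let $\mathcal D$ be the convex set of $2\times2$ matrices whose entries have an argument in $[-1/10,1/10]$ and a real part in $[1/A,A]$, with $A=2e^{2c}\omega^2$. By (A), each entry of $\hZ(\theta)$ is within a factor $e^{2c}\omega^2$ of $\widehat\zeta$. Together with (\ref{near}), this gives $\hZ(z)\in\widehat\zeta\,\mathcal D$. Any convex combination of copies of $\hZ(z)$ then belongs to $v\mathcal D$, where $v$ is the same combination of the copies of $\widehat\zeta$.

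On $v\mathcal D$, the denominator in (\ref{factor}) has real part at least $v^2/(2A^2)$. Thus $\Lambda$ is holomorphic near $v\mathcal D$, so that $\widehat U$ is holomorphic on $\mathcal U$. Differentiating under the integral, we also get
\begin{equation}\label{Lam}
|\Lambda|\lesssim v^{-2}\qquad\mbox{and}\qquad|\nabla^2\Lambda|\lesssim v^{-4}\qquad\mbox{on }v\mathcal D .
\end{equation}

For $b\ge1$, let $v_b,v_b'$ be the averages of the copies of $\widehat\zeta$ that correspond to $\mathbf A_b,\mathbf A_b'$. Taylor's formula at the midpoint of $[\mathbf A_b,\mathbf A_b']$ gives
\[
|\Delta_b(z)|\lesssim\big(v_b^{-4}+v_b'^{\,-4}\big)\,|\mathbf A_b(z)-\mathbf A_b'(z)|^2 .
\]
By convexity and lemma~\ref{l3}, $\EE(v_b^{-16})\le\EE(\widehat\zeta^{-16})\le C\zeta^{-16}$. Since $|\hZ(z)|\lesssim\widehat\zeta$, the same lemma and the Marcinkiewicz-Zygmund inequality give $\EE|\mathbf A_b-\mathbf A_b'|^8\lesssim\zeta^82^{-4b}$. By the Cauchy-Schwarz inequality,
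\begin{equation}\label{Db}
\EE\,|\Delta_b(z)|^2\lesssim\zeta^{-4}\,4^{-b}.
\end{equation}
This also holds for $b=0$, by (\ref{Lam}).

The sum $\sum_{b'\le b}\EE\,\Delta_{b'}$ telescopes to the expectation of $\Lambda$ at an average of $2^b$ copies of $\hZ$. These variables are bounded in $\mathbb L_2$ uniformly in $b$, by (\ref{Lam}) and lemma~\ref{l3}. By the law of large numbers, their expectations tend to $\Lambda(\bZ)$. The second factor in (\ref{Uhat}) therefore has mean $\Lambda(\bZ)$. By (\ref{Db}), its second moment is $\lesssim\zeta^{-4}\sum_b(3/4)^b$.

The first factor in (\ref{Uhat}) has mean $\det\bZ$, by lemma~\ref{l1}. Since $(1-1/M)^{L-1}\ge1/e$, lemmas~\ref{l2} and~\ref{l3} show that its second moment is $\lesssim\rho^{2L}\zeta^4$. The two factors are independent, and (\ref{factor}) ends the proof.
\end{proof}

We now pass to Chebyshev expansions $f=\sum_kf_kT_k$. With $|k|=\max_ik_i$, let $\cH$ be the Hilbert space with norm
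\[
\|f\|_{\cH}^2=\sum_k(1+|k|)^{2d+8}f_k^2 .
\]
In one variable, $|T_k'|\le k^2$ and $|T_k''|\le k^4$ on $[-1,1]$. Hence
\begin{equation}\label{embed}
\|f\|_{C^2}\le C\sum_k(1+|k|)^4|f_k|\le C\|f\|_{\cH}.
\end{equation}

\begin{lem}\label{l4}
For all $k\in\mathbb N^d$ and $j\ge0$,
\[
\big(\EE\,\widehat U_k^{\,2}\big)^{1/2}\lesssim\rho^Le^{-\gamma|k|/\kappa}
\qquad\mbox{and}\qquad
\big(\EE\,\|\widehat U-I_j\widehat U\|_{\cH}^2\big)^{1/2}\lesssim\rho^Le^{-\gamma j/\kappa}.
\]
The same bounds hold for $|U_k|$ and $\|U-I_jU\|_{\cH}$.
\end{lem}

\begin{proof}
Up to a factor at most $2^d$, $\widehat U_k$ is the $k$-th Fourier coefficient of $\varphi\mapsto\widehat U(\cos\varphi_1,\dots,\cos\varphi_d)$. For $\gamma$ small enough, we can shift every $\varphi_i$ by $\mathrm i\gamma/\kappa$ without leaving $\mathcal U$. This produces a factor at most $e^{-\gamma|k|/\kappa}$, and the first bound follows from Minkowski's inequality and proposition~\ref{p1}.

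If $|k|<j$, then $I_jT_k=T_k$. Otherwise $I_jT_k$ is either $0$ or $\pm T_{k'}$ with $|k'|\le|k|$, because $T_{2j\pm i}=-T_i$ at the zeros of $T_j$. Consequently
\[
\|f-I_jf\|_{\cH}\le2\sum_{|k|\ge j}(1+|k|)^{d+4}|f_k| .
\]
Since $\sum_{|k|\ge j}(1+|k|)^{d+4}e^{-\gamma|k|/\kappa}\le C\kappa^{2d+4}e^{-\gamma j/(2\kappa)}$ and $\kappa\le\omega$, the second bound holds with a smaller $\gamma$. The last assertion follows from Jensen's inequality.
\end{proof}

\section{Non asymptotic estimates}\label{sest}

This section contains the proofs of the upper bounds. We shall use repeatedly that, by H\"older's inequality,
\begin{equation}\label{holder}
\sum_{t=L}^n\omega_{t-L+1,t}^{\,a}\le L^a\sum_{t\le n}e^{ac_t}.
\end{equation}

\begin{proof}[Proof of theorem~\ref{t1}]
(i) Given $(\mathsf L,\mathsf J)$, one repetition evaluates $\widehat U$ at no more than $2\mathsf J^d$ points. It then computes the coefficients of two interpolants, one coordinate at a time, in $O(\mathsf J^{d+1})$ operations. Its expected cost is at most $C\omega^9\mathsf J^{d+1}$, and $\EE(\mathsf J^{d+1})<\infty$. This proves the first cost estimate, and (\ref{holder}) gives the second.

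All polynomials used up to time $n$ have degree less than $R_n^2\max_{t\le n}c_t$ in each variable. At time $n+i$ the algorithm reads only the last $R_{n+i}\le i+CR_n$ observations. This proves the storage estimate.

(ii) We have $\ell_n^N=N^{-1}\sum_{t\le n}\sum_{i\le N}\Upsilon_t^i$, where the $\Upsilon_t^i$ are independent $\cH$-valued variables whose law does not depend on $i$. By lemma~\ref{l4},
\[
\EE\,\|\Upsilon_t^1\|_{\cH}^2\le\sum_{L\le t}\sum_{j\ge1}\frac{\EE\,\|(I_j-I_{j-1})\widehat U_{t-L+1,t}\|_{\cH}^2}{w_Lw_j'}
\le C\sum_{L\le t}e^{\sqrt L}\rho^{2L}\,\omega_{t-L+1,t}^{\,a},
\]
where we used $\sum_jj^{d+3}e^{-2\gamma j/\kappa}\le C\kappa^{d+4}$. Independent centered variables are orthogonal in $\mathbb L_2(\cH)$, so (\ref{holder}) yields
\[
\EE\,\|\ell_n^N-\EE\ell_n^N\|_{\cH}^2\le C\,\Omega_n/N .
\]

The only bias comes from the two truncations. Indeed, the sum over $j$ telescopes, and proposition~\ref{p1} gives
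\[
\EE\,\Upsilon_t^1=\sum_{L\le\min(t,R_t)}I_{j(t,L)}\,U_{t-L+1,t},\qquad j(t,L)=\lfloor R_t\,\kappa_{t-L+1,t}\rfloor .
\]
We apply lemma~\ref{l4} with $j=j(t,L)$ when $L\le R_t$, and with $j=0$ when $L>R_t$. This gives
\[
\Big\|\EE\,\Upsilon_t^1-\sum_{s\le t}U_{s,t}\Big\|_{\cH}\le Ce^{-\gamma R_t}\sum_{L\le t}\rho^{L/2}\,\omega_{t-L+1,t}^{\,a}.
\]
Now $e^{-\gamma R_t}\le C/(tN)$. Summing over $t$ with the Cauchy-Schwarz inequality, and using (\ref{expand}) and (\ref{holder}), we obtain $\|\EE\ell_n^N-\ell_n\|_{\cH}\le C\sqrt{\Omega_n}/N$ after increasing $a$. Therefore
\begin{equation}\label{mainH}
\EE\,\|\ell_n^N-\ell_n\|_{\cH}^2\le C\,\Omega_n/N,
\end{equation}
and (ii) follows from (\ref{embed}).

(iii) It suffices to prove that, for every probability measure $\pi$ and for $\pi'\propto e^f\pi$,
\begin{equation}\label{tilt}
\|\pi'-\pi\|_{\tv}\le\sigma(\pi)\,\Lip(f).
\end{equation}
Take $(h,\theta_0)$ as in the definition of $\sigma(\pi)$. We may assume that $f(\theta_0)=0$ and $\delta:=h\,\Lip(f)\le1$. By convexity,
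\[
|e^{f(\theta)}-1|\le e^{\delta|\theta-\theta_0|/h}-1\le\delta\,(e^{|\theta-\theta_0|/h}-1),
\]
so $\pi(|e^f-1|)\le\delta$. Comparing both $\pi'$ and $\pi$ with the measure $e^f\pi$, we get
\[
2\|\pi'-\pi\|_{\tv}\le|1-\pi(e^f)|+\pi(|e^f-1|)\le2\delta .
\]
This proves (\ref{tilt}), which we apply to $f=\ell_n^N-\ell_n$.
\end{proof}

The next lemma turns quadratic bounds on a log-likelihood into a bound on the width.

\begin{lem}\label{l5}
Suppose that $\pi_0$ has a density bounded above and away from zero on $\Theta$. Let $\theta^\star\in\Theta$, $h\in(0,1]$, $\Xi\ge0$ and $\gamma_0,\gamma_1>0$, and write $u=|\theta-\theta^\star|/h$. If
\begin{equation}\label{quad}
-\gamma_1u^2-\Xi u\le f(\theta)-f(\theta^\star)\le-\gamma_0u^2+\Xi u\qquad\mbox{on }\Theta,
\end{equation}
then the measure $\pi\propto e^f\pi_0$ satisfies
\[
C^{-1}e^{-\Xi}h^d\le\pi_0\big(e^{f-f(\theta^\star)}\big)\le Ce^{C\Xi^2}h^d
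\qquad\mbox{and}\qquad\sigma(\pi)\le C(1+\Xi)h,
\]
where $C$ depends only on $d,\gamma_0,\gamma_1$ and the bounds on the prior density.
\end{lem}

\begin{proof}
The lower bound is obtained by integrating over $\{u\le1\}$, and the upper bound is a Gaussian integral. The same two computations give $\pi(e^{(1+\Xi)u})\le e^{C(1+\Xi)^2}$. For $b\ge1$, Jensen's inequality then yields
\[
\pi(e^{u/b})\le\pi\big(e^{(1+\Xi)u}\big)^{1/(b(1+\Xi))}\le e^{C(1+\Xi)/b}.
\]
This is at most $2$ when $b$ is a large enough multiple of $1+\Xi$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t2}]
Constants may now depend on the law of the data and on the prior. Under (S), we have $\EE(\omega_{t-L+1,t}^{\,b})\le C_bL^b$ for every $b\ge1$, and $\EE\,\Omega_n\le Cn$. The cost estimate for each step thus follows from theorem~\ref{t1}(i).

Lemma~\ref{l4} and the inequality $e^{-\gamma|k|/\kappa}\le C\kappa^{2d+5}(1+|k|)^{-2d-5}$ show that
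\begin{equation}\label{coef4}
\big(\EE\,(U_{s,s+L-1})_k^4\big)^{1/4}\le C\rho^{L/2}(1+|k|)^{-2d-5}.
\end{equation}
In particular, the series $\bar\ell=\sum_{L\ge1}\EE\,U_{2,L+1}$ converges in $\cH$. For $s\ge2$, the term $U_{s,s+L-1}$ is a fixed function of $(Y_s,\dots,Y_{s+L-1})$. By (\ref{expand}),
\[
\ell_n-n\bar\ell=\sum_{L\ge1}\ \sum_{s=2}^{n-L+1}\big(U_{s,s+L-1}-\EE\,U_{s,s+L-1}\big)+\sum_{t\le n}U_{1,t}-\sum_{L\ge1}\min(n,L)\,\EE\,U_{2,L+1}.
\]
The last two sums are bounded in $\mathbb L_2(\cH)$, uniformly in $n$.

For the first one, we use Davydov's inequality \cite{dav}: functions $\phi,\phi'$ of two blocks of observations at distance $i$ satisfy $|\mathrm{Cov}(\phi,\phi')|\le C\alpha(i)^{1/2}\|\phi\|_4\|\phi'\|_4$. By (\ref{coef4}), the $k$-th coefficient of the inner sum has variance at most $CnL\rho^L(1+|k|)^{-4d-10}$. Summing over $k$, and then over $L$ with Minkowski's inequality, we find that
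\begin{equation}\label{lln}
\EE\,\|\ell_n-n\bar\ell\,\|_{\cH}^2\le Cn .
\end{equation}
This identifies $\bar\ell$ with the limit in (S), which is of class $C^2$ by (\ref{embed}).

By (S) and compactness, there are $\gamma_0,\gamma_1>0$ such that
\[
-\gamma_1|\theta-\theta^\star|^2\le\bar\ell(\theta)-\bar\ell(\theta^\star)\le-\gamma_0|\theta-\theta^\star|^2\qquad\mbox{on }\Theta .
\]
So $\ell_n$ satisfies (\ref{quad}) with $h=n^{-1/2}$ and $\Xi=\Lip(\ell_n-n\bar\ell)/\sqrt n$, and $\EE(\Xi^2)\le C$ by (\ref{lln}). We apply theorem~\ref{t1}(iii) conditionally on the data, and then lemma~\ref{l5}, to conclude that
\[
\EE\,\|\pi_n^N-\pi_n\|_{\tv}\le\frac C{\sqrt N}\,\EE\Big((1+\Xi)\sqrt{\Omega_n/n}\Big)\le\frac C{\sqrt N}.
\]
Lemma~\ref{l6} in the appendix shows that including the state adds at most $C/\sqrt N$ to this error. The sampling costs are given by lemmas~\ref{l6} and~\ref{l7}.
\end{proof}

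\section{A lower bound}\label{slow}

We now prove theorem~\ref{t3}. All constants in this section are universal. Put
\[
h=\frac1{\beta\sqrt n}\le1,\qquad\delta=\frac18\min(\beta,N^{-1/2}),\qquad\bar\chi(k)=\frac1m\sum_x\chi(x,k).
\]

\paragraph{The width of the posterior.}
Write $y_t=(k_t,\epsilon_t,\epsilon'_t)$. The log-likelihood is $\ell_n(\theta)=\sum_{i\le2n}\log(1+\theta\vartheta_i)$, where the $\vartheta_i$ are the numbers $\beta\epsilon_t'$ and $\epsilon_t\bar\chi(k_t)/2$. Call a table \emph{balanced} if $\max_k|\bar\chi(k)|\le2\beta$, so that $|\vartheta_i|\le\beta$. For $|x|\le1/2$ we have $x-x^2\le\log(1+x)\le x-x^2/3$. Hence, for a balanced table, $\ell_n$ satisfies (\ref{quad}) with
\begin{equation}\label{quadhard}
\theta^\star=0,\qquad\gamma_0=1/3,\qquad\gamma_1=2,\qquad\Xi=h\,\Big|\sum_i\vartheta_i\Big| .
\end{equation}
The $\vartheta_i$ are independent and centered, so $\EE(\Xi^2)\le2$. Lemma~\ref{l5} gives $\EE\,\sigma(\pi_n)\le Ch$ for every balanced table.

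\paragraph{A random table.}
Draw independent uniform signs $\tau_1,\dots,\tau_m$. Given these, draw the entries $\chi(x,k)$ independently with mean $\delta\tau_k$. As $m\to\infty$, Hoeffding's inequality shows that $\max_k|\bar\chi(k)-\delta\tau_k|\to0$ in probability. In particular, the table is balanced with probability tending to one. The labels $k_1,\dots,k_n$ are also distinct with probability tending to one, and we condition on this event. For large $m$, the conditional expected number of entries read is at most $2Nn$.

The signs $\tau_t'=\epsilon_t\tau_{k_t}$ are then independent, uniform and independent of the data. Put $S=\sum_t\tau'_t$ and $S_0=\sum_t\epsilon'_t$. Replacing $\bar\chi(k)$ by $\delta\tau_k$ changes $\pi_n$ by an amount that tends to zero in probability, in total variation. It produces the measure
\[
\pi^S(d\theta)\propto e^{S\,\mathrm{artanh}(\delta\theta/2)}\,\big(1-\delta^2\theta^2/4\big)^{n/2}\prod_t(1+\beta\theta\epsilon_t')\,d\theta .
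\]
Let $\phi(S)=\pi^S((0,1])$ and $\widehat\phi=\widehat\pi_n((0,1])$. It is enough to show that, uniformly in large $m$,
\begin{equation}\label{goal}
\EE\,|\widehat\phi-\phi(S)|\ge\delta/(C\beta).
\end{equation}
Indeed, averaging over the table then gives a balanced table with the required error.

\paragraph{The algorithm cannot locate $S$.}
Let $\mathcal T$ be the $\sigma$-field generated by the data, the internal randomness of the algorithm, and the entries it has read. The likelihood of these entries factorizes over the columns, even when they are chosen adaptively. So the $\tau_t'$ are independent given $\mathcal T$.

As entries are read, the conditional mean of each $\tau'_t$ is a martingale started at zero. A new entry moves at most one of these martingales, and by at most $\mathrm{artanh}\,\delta\le2\delta$. Therefore
\[
\sum_t\EE\big(\EE(\tau'_t|\mathcal T)^2\big)\le4\delta^2\cdot2Nn\le n/4 .
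\]
Let $S'$ be a conditionally independent copy of $S$ given $\mathcal T$. Then $\EE(S-S')^2\ge3n/2$ and $\EE(S-S')^4\le16\,\EE S^4\le48n^2$. The Paley-Zygmund inequality gives $\PP((S-S')^2\ge3n/4)\ge1/100$. By Chebyshev's inequality, the event
\[
\mathcal A=\big\{(S-S')^2\ge3n/4\ \mbox{ and }\ \max(|S|,|S'|,|S_0|)\le30\sqrt n\,\big\}
\]
has probability at least $1/100-1/300$.

\paragraph{The posterior is sensitive to $S$.}
On $\mathcal A$, the log-densities of $\pi^S$ and $\pi^{S'}$ satisfy (\ref{quad}) with the constants (\ref{quadhard}) and $\Xi=60$. Up to an additive constant, the log-density of $\pi^v$ is affine in $v$. It therefore satisfies the same bounds for every real $v$ between $S$ and $S'$. By lemma~\ref{l5}, $\pi^v$ dominates $C^{-1}$ times the uniform law on $[-h,h]$. Writing a covariance as a double integral, we deduce that
\[
\phi'(v)=\mathrm{Cov}_{\pi^v}\big(1_{\{\theta>0\}},\,\mathrm{artanh}(\delta\theta/2)\big)\ge h\delta/C .
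\]
Thus $|\phi(S)-\phi(S')|\ge h\delta\sqrt n/C=\delta/(C\beta)$ on $\mathcal A$. Since $\widehat\phi$ is $\mathcal T$-measurable,
\[
2\,\EE\,|\widehat\phi-\phi(S)|\ge\EE\,|\phi(S)-\phi(S')| .
\]
This proves (\ref{goal}) and the theorem.\qed

\appendix
\section{Appendix: sampling from the approximation}

\begin{lem}\label{l6}
Assume (A). For every $\theta$, the state selected in section~\ref{smod} has a law within $C/\sqrt N$ of $\mathbb Q_{n,\theta}(X_n\in\cdot)$ in total variation. Under (S), its expected cost is at most $CN$.
\end{lem}

\begin{proof}
Let $\eta$ be the law of $x_n$ under the normalized path measure on the window $[s,n]$ in (\ref{Zst}). If $s=1$, this is the target law. Otherwise, $\eta$ and the target are obtained by applying the same $R_1$ Markov transitions to two laws at time $s-1$. Each transition is proportional to $H_{p,\theta}(x,x')\,h_p(x')\,\lambda(dx')$ for some $h_p>0$, and so dominates $e^{-2c}$ times a fixed probability measure. The two laws are therefore within $(1-e^{-2c})^{R_1}\le C/\sqrt N$ of each other.

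For a measurable set $A$, let $\Gamma(A)$ be the average over the $\lceil\sqrt N\rceil$ arrays of $\eta_n^M(F_n1_A)/Z_{s,n}(\theta)$. Put $\overline W=\Gamma(E)$ and $\widehat\eta=\Gamma/\overline W$. The selected state has law $\EE\,\widehat\eta$, while $\EE\,\Gamma=\eta$. Hence
\[
\EE\,\widehat\eta(A)-\eta(A)=\EE\big(\widehat\eta(A)(1-\overline W)^2\big)-\mathrm{Cov}\big(\Gamma(A),\overline W\big).
\]
Both terms are at most $C/\sqrt N$ in absolute value, by lemma~\ref{l3}. Under (S), the expected cost is at most $C\sqrt N\,\EE(\omega_{s,n}^9)\le C\sqrt NR_1^9\le CN$.
\end{proof}

\begin{lem}\label{l7}
Assume (A) and (S), and suppose that the prior density can be evaluated at unit cost and has a known upper bound. Then $\pi_n^N$ can be sampled exactly at the cost stated in theorem~\ref{t2}.
\end{lem}

\begin{proof}
We use rejection sampling, with an envelope found by branch and bound. Write $f=\ell_n^N$ and $D=d\sum_k|k|^4|f_k|$, which bounds the norm of $\nabla^2f$ on $\Theta$. For a cube $Q$ of diameter $h$, let $b(Q)$ be $Dh^2$ plus the maximum over $Q$ of the tangent plane of $f$ at the center of $Q$. Then
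\[
\max_Qf\le b(Q)\le\max_Qf+2Dh^2 .
\]

Starting from $\Theta$, split every surviving cube into $2^d$ halves, and discard the new cubes for which
\[
b(Q)<\max_{Q'}b(Q')-2Dh^2-d\log n,
\]
the maximum being taken over the new cubes. Stop as soon as the side length is at most $n^{-1/2}$. A cube containing a maximizer of $f$ always survives. On discarded cubes, $f\le\max f-d\log n$. Each surviving cube contains a point where $f\ge\max f-4Dh^2-d\log n$. Let $\mathcal S$ be the union of the final cubes and let $b^\star$ be their largest value of $b$. Then $e^f\le e^{b^\star}(1_{\mathcal S}+n^{-d})$. Multiplied by the bound on the prior density, this is a valid envelope, and it is a mixture of uniform laws.

The polynomial $f$ satisfies (\ref{quad}) at the scale $n^{-1/2}$, with $\Xi=\Lip(f-n\bar\ell)/\sqrt n$. By (\ref{embed}), (\ref{mainH}) and (\ref{lln}), both $\Xi$ and $D/n$ are bounded in $\mathbb L_2$, uniformly in $(n,N)$. Restrict to an event on which they are bounded by a constant, and let $C$ depend on this constant.

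By (\ref{quad}), the survivors of diameter $h$ lie within a distance $C(h+\sqrt{\log(en)/n})$ of $\theta^\star$. There are thus at most $C\log^{d/2}(en)$ of them at each of the $O(\log(en))$ levels. Moreover, $b^\star\le f(\theta^\star)+C$, so the envelope has mass at most $Ce^{f(\theta^\star)}n^{-d/2}\log^{d/2}(en)$. By lemma~\ref{l5}, the expected number of proposals is at most $C\log^{d/2}(en)$.

Finally, one evaluation of $f$ and $\nabla f$ costs $O((R_n^2\max_{t\le n}c_t)^d)$, and under (S) the ratio $\max_{t\le n}c_t/\log(en)$ is bounded in probability.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{bg} J. Blanchet and P. Glynn. Unbiased Monte Carlo for optimization and functions of expectations via multi-level randomization. \emph{Proc. Winter Simulation Conference} (2015).
\bibitem{carvalho} C. Carvalho, M. Johannes, H. Lopes and N. Polson. Particle learning and smoothing. \emph{Statist. Sci.} 25 (2010).
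\bibitem{smc2} N. Chopin, P. Jacob and O. Papaspiliopoulos. SMC$^2$: an efficient algorithm for sequential analysis of state space models. \emph{J. R. Stat. Soc. B} 75 (2013).
\bibitem{cm} D. Crisan and J. M\'iguez. Uniform convergence over time of a nested particle filtering scheme for recursive parameter estimation in state-space Markov models. \emph{Adv. Appl. Probab.} 49 (2017).
\bibitem{dav} Yu. Davydov. Convergence of distributions generated by stationary stochastic processes. \emph{Theory Probab. Appl.} 13 (1968).
\bibitem{ddp} G. Deligiannidis, A. Doucet and M. Pitt. The correlated pseudomarginal method. \emph{J. R. Stat. Soc. B} 80 (2018).
\bibitem{fk} P. Del Moral. \emph{Feynman-Kac Formulae}. Springer (2004).
\bibitem{dds} P. Del Moral, A. Doucet and S. S. Singh. A backward particle interpretation of Feynman-Kac formulae. \emph{ESAIM: M2AN} 44 (2010).
\bibitem{dds2} P. Del Moral, A. Doucet and S. S. Singh. Uniform stability of a particle approximation of the optimal filter derivative. \emph{SIAM J. Control Optim.} 53 (2015).
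\bibitem{dg} P. Del Moral and M. Gerber. A perturbation theory for Feynman-Kac models and their particle interpretations. arXiv:2610.21587 (2026).
\bibitem{dl} C. Dubarry and S. Le Corff. Non-asymptotic deviation inequalities for smoothed additive functionals in nonlinear state-space models. \emph{Bernoulli} 19 (2013).
\bibitem{erol} Y. Erol, L. Li, B. Ramsundar and S. Russell. The extended parameter filter. \emph{Proc. ICML} (2013).
\bibitem{pass} J. Huggins, R. Adams and T. Broderick. PASS-GLM: polynomial approximate sufficient statistics for scalable Bayesian GLM inference. \emph{Proc. NeurIPS} (2017).
\bibitem{hk} M. H\"urzeler and H. K\"unsch. Approximating and maximising the likelihood for a general state-space model. In \emph{Sequential Monte Carlo Methods in Practice}, Springer (2001).
\bibitem{jls} P. Jacob, F. Lindsten and T. Sch\"on. Smoothing with couplings of conditional particle filters. \emph{J. Amer. Statist. Assoc.} 115 (2020).
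\bibitem{kantas} N. Kantas, A. Doucet, S. S. Singh, J. Maciejowski and N. Chopin. On particle methods for parameter estimation in state-space models. \emph{Statist. Sci.} 30 (2015).
\bibitem{km} S. Karlin and J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9 (1959).
\bibitem{liuwest} J. Liu and M. West. Combined parameter and state estimation in simulation-based filtering. In \emph{Sequential Monte Carlo Methods in Practice}, Springer (2001).
\bibitem{mcd} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge University Press (1989).
\bibitem{mcleish} D. McLeish. A general method for debiasing a Monte Carlo estimator. \emph{Monte Carlo Methods Appl.} 17 (2011).
\bibitem{paris} J. Olsson and J. Westerborn. Efficient particle-based online smoothing in general hidden Markov models: the PaRIS algorithm. \emph{Bernoulli} 23 (2017).
\bibitem{papa} A. Papavasiliou. A uniformly convergent adaptive particle filter. \emph{J. Appl. Probab.} 42 (2005).
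\bibitem{rg} C.-H. Rhee and P. Glynn. Unbiased estimation with square root convergence for SDE models. \emph{Oper. Res.} 63 (2015).
\bibitem{storvik} G. Storvik. Particle filters for state-space models with the presence of unknown static parameters. \emph{IEEE Trans. Signal Process.} 50 (2002).
\bibitem{td} V. Tadi\'c and A. Doucet. Bias of particle approximations to optimal filter derivative. \emph{SIAM J. Control Optim.} 59 (2021).
\bibitem{vdv} H. R. van der Vaart. A note on Wilks' internal scatter. \emph{Ann. Math. Statist.} 36 (1965).
\bibitem{yad} S. Y{\i}ld{\i}r{\i}m, C. Andrieu and A. Doucet. Scalable Monte Carlo inference for state-space models. arXiv:1809.02527 (2018).
\end{thebibliography}

\end{document}
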